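# Finiteness, bi-Lipschitz charts and Huber's theorem under an $L^{n/2}$ curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that complete noncollapsed $n$-manifolds with $\int|\mathrm{Rm}|^{n/2}\le\Lambda$ fall into finitely many diffeomorphism types. Each noncompact one is conformal to a compact orbifold, with a continuous $W^{2,n/2}$ metric, minus finitely many points. No Ricci bound, Sobolev inequality or condition on derivatives of the curvature is assumed. The local result behind this is that small $L^{n/2}$ curvature gives almost isometric coordinates. In particular, graphs of $W^{2,n}$ functions are Lipschitz manifolds.

## 1. Introduction

Huber [Hu] proved that a complete surface of finite total curvature is conformal to a closed surface minus finitely many points. In dimension $n\ge 3$ the scale-invariant total curvature is $\int|\mathrm{Rm}|^{n/2}$. The known results on what it controls require further hypotheses.

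- **Conformal compactification.** The theorems of [CQY, CH, CL] start from a domain in a given manifold. Herzlich [Her] constructs a compactification assuming asymptotic flatness and pointwise decay. Laurain and Martino [LM] construct a $W^{2,2p}$ conformal extension across a puncture in dimension four, assuming among other things that the Bach tensor is in $L^p$, $p>1$. Ends have been shown to be asymptotically locally Euclidean under pointwise curvature decay or for critical metrics [BKN, TV].
- **Finiteness.** Anderson and Cheeger [AC] proved diffeomorphism finiteness under a two-sided Ricci bound. Jiang and Wei [JW] need only a lower Ricci bound, or its $L^p$ version with $p>n/2$; see also [Q].
- **Small curvature.** Without Ricci bounds, M.-C. Lee and T.-K. Lee [LL] obtain bi-Hölder charts and a diffeomorphism to $\mathbb R^n$, assuming a Sobolev inequality and an upper volume bound. They ask whether the upper volume bound is needed, and whether the finiteness theorem of [JW] holds without a Ricci assumption.
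- **Bi-Lipschitz charts.** These exist on surfaces with $L^2$ second fundamental form, by Toro [T] and Müller–Šverák [MŠ]. Martino and Rivière [MR] construct them for metrics on $\mathbb R^n$ whose curvature is small in the Lorentz space $L^{(n/2,1)}\subsetneq L^{n/2}$.

### Results

Throughout, $n\ge3$, and manifolds are smooth, connected and without boundary. We call $M$ **$v$-noncollapsed** if
$$\operatorname{vol}B(x,r)\ge vr^n\qquad\text{for all }x\in M,\ 0<r<\operatorname{diam}M\le\infty .$$

**Theorem A.** *The complete $v$-noncollapsed $n$-manifolds with $\int|\mathrm{Rm}|^{n/2}\le\Lambda$, compact or not, fall into finitely many diffeomorphism types. They satisfy $\operatorname{vol}B(x,r)\le C(n,v,\Lambda)r^n$ for all $x$ and $r$.*

By Bishop–Gromov, this contains the $L^{n/2}$ finiteness theorems of [AC, JW]. Sobolev inequalities imply noncollapsing [Heb, Ch. 2], so Theorem A answers both questions of [LL].

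Write $\delta$ for the Euclidean metric, $B_r$ for the Euclidean ball about $0$, and $A_k=\{2^k\le|z|\le2^{k+1}\}$. We use the scale-invariant norm
$$\|h\|_{X(U)}=\|h\|_{L^\infty(U)}+\|\partial h\|_{L^n(U)}+\|\partial^2h\|_{L^{n/2}(U)} .$$

**Theorem B (Huber's theorem).** *For a complete noncompact $(M^n,g)$ the following are equivalent.*

1. *$M$ is $v$-noncollapsed for some $v>0$, and $\int|\mathrm{Rm}|^{n/2}<\infty$.*
2. *Outside a compact set, $M$ is a finite disjoint union of ends $\{|z|>R\}/\Gamma$, where $\Gamma\subset O(n)$ is finite and acts freely on the sphere, and on each end*
$$\sum_k\|g-\delta\|_{X(A_k)}^{n/2}<\infty. \tag{1}$$

*In this case $M$ is conformal to the complement of finitely many points in a compact orbifold. The orbifold metric is of class $C^0\cap W^{2,n/2}$ and is smooth away from these points.*

Noncollapsing cannot be dropped: consider lens spaces in Theorem A and $T^{n-1}\times\mathbb R$ in Theorem B.

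An **$\eta$-chart of radius $r$ at $p$** is a smooth embedding $\varphi:B_r\to M$ with $\varphi(0)=p$ and $\|\varphi^*g-\delta\|_{X(B_r)}\le\eta$.

**Theorem C.** *There are $\varepsilon_0,c>0$ depending on $n,v$, and $C=C(n)$, with the following property. Let $B(p,R)$ have compact closure, and let $\operatorname{vol}B(x,r)\ge vr^n$ whenever $d(p,x)+r\le R$. If $\varepsilon=\|\mathrm{Rm}\|_{L^{n/2}(B(p,R))}\le\varepsilon_0$, then $p$ has a $C\varepsilon$-chart of radius $cR$.*

The main point is the $L^\infty$ bound, since $W^{2,n/2}\not\subset L^\infty$.

The next result treats the punctured ball of [LM] in all dimensions, with volume conditions in place of the Bach condition.

**Theorem D.** *Let $g$ be a smooth metric on $B_1\setminus\{0\}$ whose distance extends to a metric on $B_1$ inducing the usual topology. Suppose $\mathrm{Rm}\in L^{n/2}$. Suppose also that, near $0$, $\operatorname{vol}B(0,r)\le Vr^n$, and $\operatorname{vol}B(x,r)\ge vr^n$ for $r\le d(0,x)/2$. Then, after a diffeomorphism between punctured neighbourhoods of $0$, $g$ extends to a $C^0\cap W^{2,n/2}$ Riemannian metric.*

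**Corollary E.**

1. *A complete noncompact $v$-noncollapsed manifold with $\varepsilon=\|\mathrm{Rm}\|_{L^{n/2}}\le\varepsilon(n,v)$ is $(1+C\varepsilon)$-bi-Lipschitz diffeomorphic to $\mathbb R^n$.*
2. *The complete $n$-manifolds immersed in Euclidean spaces with $\int|\mathrm{II}|^n\le\Lambda$ fall into finitely many diffeomorphism types. The noncompact ones satisfy Theorem B with every $\Gamma$ trivial.*
3. *The graph of a function $u\in W^{2,n}_{\rm loc}(\mathbb R^n)$ has local bi-Lipschitz parametrizations, with constants arbitrarily close to $1$.*
4. *The closed conformal four-manifolds with Yamabe constant at least $Y_0>0$, $\int|W|^2\le\Lambda$ and Euler characteristic at least $-\Lambda$ fall into finitely many diffeomorphism types.*

### Method and analytic inputs

As in [Hél, MR], we obtain coordinates from a Coulomb coframe. The new step is to make the coframe closed by a *bounded* correction, using the Bourgain–Brezis theorem. A gluing argument and a blow-up in the style of [A] then give Theorem C. Globally we follow the body-and-neck scheme of [AC]. Volume monotonicity is unavailable, and §4 replaces it by a counting argument.

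We use two analytic results.

**(U)** ([U]; see also [W, Thm. 6.1].) A smooth metric connection on a closed Euclidean ball, whose curvature $F$ is small in $L^{n/2}$, has a Coulomb gauge $d+A$ with $\|A\|_{L^n}+\|\partial A\|_{L^{n/2}}\le C\|F\|_{L^{n/2}}$. This gauge is smooth in the interior.

**(BB)** For every $1$-form $\omega\in C_c^\infty(\mathbb R^n)$ there is a $1$-form $k$ with $dk=d\omega$ and $\|k\|_{X(\mathbb R^n)}\le C\|\partial^2\omega\|_{L^{n/2}}$.

The bound on $\|k\|_{L^\infty}+\|\partial k\|_{L^n}$ in (BB) is due to Bourgain and Brezis [BB, Thm. 5]. The full statement is due to Maz'ya [Ma] for $n=4$. In general it is the case $\ell=1$, $p=n/2$ of the recent preprint [D+, Thm. 1.1].

That preprint is needed only for the estimates on second derivatives of $g$. If the last terms of $\|\cdot\|_X$ and of the quantity $[\,\cdot\,]$ below are deleted, the same constructions work with [BB] alone. They give Theorem A, all topological and bi-Lipschitz conclusions, and $C^0\cap W^{1,n}$ extensions.

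## 2. Improving and gluing charts

In this section constants depend only on $n$, and $\eta$ is small. For smooth $f:U\to\mathbb R^n$ put
$$[f]_U=\|\operatorname{dist}(Df,O(n))\|_{L^\infty(U)}+\|D^2f\|_{L^n(U)}+\|D^3f\|_{L^{n/2}(U)} .$$
We record three elementary facts.

**(F1)** The image of an $\eta$-chart $\varphi$ of radius $r$ at $p$ contains $B(p,0.9r)$. On $B_{r/4}$ the chart changes distances by a factor $1+O(\eta)$.

A transition map between $\eta$-charts has $[\,\cdot\,]\le C\eta$, by the transformation law of the Christoffel symbols. If $f$ is injective and $[f],[f']\le\eta$, then the chain rule bounds $[f^{-1}]$, $[f'\circ f]$ and $\|(\varphi\circ f)^*g-\delta\|_X$ by $C\eta$.

**(F2)** Let $f$ map a ball $B\subset\mathbb R^n$ to $\mathbb R^d$. If $Df$ is everywhere within $\eta$ of a linear isometry and $\|D^2f\|_{L^n}\le\eta$, then $f$ is $(1+C\eta)$-bi-Lipschitz.

Indeed, let $L$ be the mean of $Df$ on $B\cap B(x,2|x-y|)$. By the Poincaré inequality, $L$ is within $C\eta$ of an isometry. The Sobolev and Morrey inequalities give $|f(x)-f(y)-L(x-y)|\le C\eta|x-y|$.

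**(F3)** Let $S\subset\mathbb R^n$ have diameter at most $r$ and contain a ball of radius $r/10$. A map $S\to\mathbb R^n$ that changes distances by at most $\eta r$ is within $C\eta r$ of a rigid motion. This follows by polarization.

**Lemma 1.** *There is $\eta_0>0$ such that the following holds. If $p$ has an $\eta_0$-chart of radius $r$, and $\varepsilon=\|\mathrm{Rm}\|_{L^{n/2}}\le\eta_0$ on its image, then $p$ has a $C\varepsilon$-chart of radius $r/4$.*

*Proof.* Scale to $r=1$ and work in the chart. Apply (U) to the Levi-Civita connection on $\overline B_{3/4}$. We get a smooth orthonormal coframe $\theta=(\theta^1,\dots,\theta^n)$ with
$$\nabla\theta=-A\otimes\theta,\qquad \|A\|_{L^n}+\|\partial A\|_{L^{n/2}}\le C\varepsilon .$$
Writing this equation in coordinates gives $\|\partial\theta\|_{L^n}+\|\partial^2\theta\|_{L^{n/2}}\le C\eta_0$. The exterior derivative satisfies a better bound: since $d\theta=-A\wedge\theta$, we have $\|d\theta\|_{W^{1,n/2}}\le C\varepsilon$.

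The regularized Poincaré operator on a ball gains one Sobolev derivative and preserves smoothness [CM]. Applying it and cutting off, we find $\omega\in C_c^\infty(\mathbb R^n)$ with $d\omega=d\theta$ on $B_{1/2}$ and $\|\omega\|_{W^{2,n/2}}\le C\varepsilon$.

By (BB) there is $k$ with $dk=d\omega$ and $\|k\|_X\le C\varepsilon$. We can take $k$ smooth: replace it by $J*k+\omega-J*\omega$ for a sufficiently concentrated mollifier $J$.

On $B_{1/2}$ we now have $\theta-k=dy$ for a smooth map $y$ with $y(0)=0$ and $[y]\le C\eta_0$. By (F2), $y$ is an embedding whose image contains $B_{1/4}$. Regard $k$ as a matrix and put $H=k(Dy)^{-1}$. Then $\|H\|_X\le C\varepsilon$ and
$$(y^{-1})^*g=\big((I+H)^T(I+H)\big)\circ y^{-1}.$$
So $y^{-1}$ gives the required chart. ∎

Transition maps between good charts may spiral, so they need not be $C^1$-close to rigid motions. For this reason we smooth them before cutting them off.

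**Lemma 2.** *Let $K\subset V\subset\mathbb R^n$, with $V$ open and $\operatorname{dist}(K,\mathbb R^n\setminus V)\ge s$. Let $h:V\to\mathbb R^n$ be smooth, with $|h-\mathrm{id}|\le\eta s$ and $[h]_{V\cap B}\le\eta$ for every ball $B$ of radius $s$. Then there is a smooth map $\tilde h$ on $\mathbb R^n$, equal to $h$ on $K$ and to the identity off $V$, with $|\tilde h-\mathrm{id}|\le\eta s$ and $[\tilde h]_B\le C\eta$ for all such $B$. The construction preserves equivariance under subgroups of $O(n)$.*

*Proof.* Take $s=1$, $u=h-\mathrm{id}$, and a radial mollifier $J$ supported in $B_1$. Choose $\chi:\mathbb R^n\to[0,1]$, invariant under the given symmetries, equal to $1$ on $K$, supported within distance $1/2$ of $K$, and with $\|\chi\|_{C^3}\le C$.

Fix smooth $a,b:[0,1]\to[0,1]$ with $a=0$ near $0$, $a=1$ on $[\frac13,1]$, $b=1$ on $[0,\frac23]$, and $b=0$ near $1$. Put $\tau=c\,b(\chi)$, where $c$ is so small that $\tau\le\frac18$ and $|\nabla\tau|\le\frac12$. Define
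$$\tilde h(x)=x+a(\chi(x))\int u(x+\tau(x)z)J(z)\,dz .$$

On balls of radius $1/2$ centred in $\operatorname{supp}\chi$, interpolation gives $\|u\|_{W^{2,n}}+\|u\|_{W^{3,n/2}}\le C\eta$. The maps $x\mapsto x+\tau(x)z$ are uniformly bi-Lipschitz, with bounded derivatives up to order three. Minkowski's inequality therefore gives the bounds on $D^2\tilde h$ and $D^3\tilde h$.

Where $\chi<\frac23$ the convolution has a fixed scale, so $|D\tilde h-I|\le C\eta$. Where $\chi>\frac13$,
$$D\tilde h(x)=\int Dh(x+\tau z)(I+z\otimes\nabla\tau)J(z)\,dz .$$
If $\tau(x)=0$, this equals $Dh(x)$. Otherwise, since $\int zJ=0$, the Poincaré inequality puts it within $C\eta$ of the mean of $Dh$ on $B(x,\tau(x))$. That mean is within $C\eta$ of $O(n)$. ∎

**Proposition 3 (gluing).** *There are $\eta_1,\lambda,C>0$ with the following property. Let $M,M'$ be Riemannian $n$-manifolds and $E\subset M$. Let $s:M\to(0,\infty)$ be $1$-Lipschitz, and let $\xi:E\to[0,\eta_1]$. Let $F$ be a map into $M'$, not necessarily continuous, such that for each $x\in E$:*

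- *$x$ and $F(x)$ have $\xi(x)$-charts $\varphi_x,\varphi_x'$ of radius $s(x)$;*
- *$F$ is defined on $B(x,s(x))$ and changes distances there by at most $\xi(x)s(x)$.*

*Put $\xi^*(x)=\sup_{E\cap B(x,s(x))}\xi$. Then there is a smooth map $f:\bigcup_{x\in E}B(x,\lambda s(x))\to M'$ which embeds each $B(x,\lambda s(x))$ onto a set containing $B(F(x),\lambda s(x)/2)$, and satisfies on that ball*
$$d(f,F)\le C\xi^*(x)s(x),\qquad [(\varphi'_x)^{-1}f\varphi_x]\le C\xi^*(x).$$

*Proof.* Let $\lambda\le10^{-3}$. Choose a maximal family $x_a\in E$ such that the balls $B(x_a,r_a/3)$ are disjoint, where $r_a=\lambda s(x_a)$. Every $B(x,\lambda s(x))$ with $x\in E$ then lies in some $B(x_a,4r_a)$.

Call $a,b$ neighbours if $B(x_a,20r_a)$ meets $B(x_b,20r_b)$. A volume count in a chart bounds the number of neighbours independently of $\lambda$. So we can colour the indices with $N=N(n)$ colours, giving neighbours different colours. Now fix $\lambda=1/(1000N)$.

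By (F1) and (F3), there is a rigid motion $T_a$ such that $\psi_a=\varphi_{x_a}'T_a$ is within $C\xi(x_a)s(x_a)$ of $F\varphi_{x_a}$ on $B_{s(x_a)/10}$. We construct maps
$$f_a=\psi_a\,h_a\,\varphi_{x_a}^{-1}$$
one colour at a time, with $[h_a]$ and $|h_a-\mathrm{id}|/r_a$ small on $B_{20r_a}$. For the first colour take $h_a=\mathrm{id}$.

Let $\sigma_i=5-i/N$, and let $U_i(\sigma)$ be the union of the balls $B(x_a,\sigma r_a)$ of colours at most $i$. Suppose that the corresponding maps $f_a|_{B(x_a,\sigma_ir_a)}$ fit together to a map $f^i$ on $U_i(\sigma_i)$. For $b$ of colour $i+1$, put
$$h=\psi_b^{-1}f^i\varphi_{x_b},\qquad V=B_{15r_b}\cap\varphi_{x_b}^{-1}U_i(\sigma_i),\qquad K=B_{10r_b}\cap\varphi_{x_b}^{-1}U_i(\sigma_{i+1}).$$
By (F1), $[h]_V$ and $|h-\mathrm{id}|/r_b$ are at most $C$ times the errors at $b$ and its neighbours. Also $\operatorname{dist}(K,\mathbb R^n\setminus V)\ge r_b/(2N)$. Let $h_b=\tilde h$ be given by Lemma 2. Then $f_b=f^i$ on $B(x_b,5r_b)\cap U_i(\sigma_{i+1})$, which completes the induction step.

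After $N$ steps the errors have grown by a factor $C(n)$. They have travelled along chains of at most $N$ neighbours, and hence by a distance less than $s/2$. For small $\eta_1$ all the compositions are defined, and each $f_a$ is an embedding by (F2). The stated properties of $f=f^N$ follow from (F1). ∎

We will use the following consequence repeatedly. Since $f$ is injective at scale $\lambda s$, it is globally injective if $F$ keeps points at distance at least $\lambda s$ further apart than $2C\xi^*s$.

## 3. Proof of Theorem C

We first describe the limits we need. Suppose that in pointed manifolds $M_j$ all points at bounded distance from the base point have $o(1)$-charts of a fixed radius. Chaining charts along paths bounds the covering numbers of balls. So a subsequence converges, in the pointed Gromov–Hausdorff sense, to a complete length space. By (F1), the charts subconverge to local isometries. Hence the limit is a flat manifold, and the volume measures converge.

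Take $R=1$. Let $r(x)$ be the supremum of the radii of $\eta_0$-charts at $x$. It has a positive lower bound on compact sets. By Lemma 1, it suffices to prove $r(p)\ge c(n,v)$ when $\varepsilon$ is small.

Suppose instead that $\varepsilon_j\to0$ and $r(p_j)\to0$. Choose $L_j\to\infty$ with $L_jr(p_j)\le1/4$. Starting from $x=p_j$, replace $x$ by a point $y\in B(x,L_jr(x))$ with $r(y)<r(x)/2$ whenever one exists. The total displacement is at most $1/2$, so the process stops at some point $x_j$.

Rescale so that $r(x_j)=1$. Then $r\ge1/2$ on $B(x_j,L_j)$. By Lemma 1, every point of $B(x_j,L_j-1)$ has an $o(1)$-chart of radius $1/10$.

A subsequence converges to a complete flat manifold $\mathbb R^n/\Pi$ whose balls of every radius $r$ have volume at least $vr^n$. A nontrivial $\Pi$ would be infinite, since it acts freely, and the volume growth would then be $o(r^n)$. So the limit is $\mathbb R^n$.

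Apply Proposition 3 to the Gromov–Hausdorff approximations $B_5\to M_j$, with $E=B_4$ and $s=1/10$. After recentring, we obtain $o(1)$-charts of radius $3$ at $x_j$. This contradicts $r(x_j)=1$. ∎

## 4. All but boundedly many regions are conical

In §§4–5, $M$ is as in Theorem A. Constants depend on $n$ and $v$ unless stated otherwise.

### 4.1 A scale function

Fix a small $\varepsilon\in(0,\varepsilon_0]$. Call a ball *heavy* if $\|\mathrm{Rm}\|_{L^{n/2}}>\varepsilon$ on it. Since $|\mathrm{Rm}|^{n/2}$ is integrable, the radii of heavy balls are bounded below.

Choose disjoint heavy balls $B(p_l,r_l)$, $l=1,2,\dots$, successively. At each step take the radius to be at most twice the infimum of the radii of heavy balls disjoint from the earlier ones. The process stops after at most $\Lambda\varepsilon^{-n/2}$ steps. Add any point $p_0$, with $r_0=\min(1,\operatorname{diam}M)$, and put
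$$P=\{p_l\},\qquad \rho=\min_l\big(r_l+d(\cdot,p_l)\big).$$

A heavy ball $B(x,r)$ meets a chosen ball. The first one it meets has $r_l\le2r$, so $\rho(x)\le5r$. Thus $B(x,\rho(x)/6)$ is not heavy. Also $\rho\le2\operatorname{diam}M$. Theorem C gives the first of the following two properties, and the second follows from the definition of $\rho$.

- **(S1)** Every $x$ has a $C\varepsilon$-chart of radius $c\rho(x)$.
- **(S2)** $\rho$ is $1$-Lipschitz. It decreases at unit rate along a minimizing geodesic from any given point to some point of $P$.

Put $t=\log\rho$ and $\tilde g=\rho^{-2}g$. Write $\tilde d$, $\tilde B$ and $|\cdot|$ for the distance, balls and volume of $\tilde g$. The function $t$ is proper and bounded below, and $|dt|_{\tilde g}=1$ almost everywhere. In particular $\tilde d$ is complete. By (S1), $\tilde g$ has uniformly bi-Lipschitz Euclidean charts of a fixed size.

### 4.2 Cells

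For $i\in\mathbb Z$, let $Q_i$ be a maximal $10$-separated subset of $\Sigma_i=\{|t-i|\le1\}$, with respect to $\tilde d$. A **cell** of level $i$ is a pair $\alpha=(i,x)$ with $x\in Q_i$. Distances between cells are $\tilde d$-distances between their centres. By chaining charts, a $\tilde d$-ball of radius $R\ge1$ has volume at most $e^{C_0R}$ and contains the centres of at most $e^{C_0R}$ cells.

With $\zeta_x=(11-\tilde d(x,\cdot))_+$, define
$$\psi_\alpha=\frac{(1-|t-i|)_+\,\zeta_x}{\max(1,\sum_{y\in Q_i}\zeta_y)},\qquad m(\alpha)=\int\langle dt,d\psi_\alpha\rangle_{\tilde g}\,d\mathrm{vol}_{\tilde g}.$$
The $\psi_\alpha$ form a uniformly Lipschitz partition of unity, and $|m(\alpha)|\le C$. Those of level $i$ sum to $(1-|t-i|)_+$. Hence
$$\sum_{\text{level}(\alpha)=i}m(\alpha)=|\{i-1<t<i\}|-|\{i<t<i+1\}| . \tag{2}$$
Thus $m(\alpha)$ is a local version of the drop in the Bishop–Gromov volume ratio. It need not be nonnegative.

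### 4.3 Limits

Let $Z_\Gamma=(\mathbb R^n\setminus\{0\})/\Gamma$, with $\rho=|z|$ and the corresponding $t$ and $\tilde g$. Then $(Z_\Gamma,\tilde g)$ is the cylinder $\mathbb R\times S^{n-1}/\Gamma$.

Call $\Gamma\subset O(n)$ *admissible* if it acts freely on the sphere and $|\Gamma|\le m_0(n,v)$, where $m_0$ is determined in the next proof. There are finitely many admissible groups up to conjugacy.

A sequence of cells $\alpha_j=(i_j,x_j)$ in manifolds $M_j$ is **remote** if $\varepsilon_j\to0$ and $\tilde d(x_j,P_j)\to\infty$.

**Lemma 4.** *Let $\alpha_j$ be remote.*

*(a) $\liminf m(\alpha_j)\ge0$.*

*(b) Suppose that $\limsup m(\beta_j)\le0$ for all sequences of cells $\beta_j$ at bounded distance from $\alpha_j$. Then a subsequence of $(M_j,\tilde d,t-i_j)$, based at $x_j$, converges together with its volume measure to $(Z_\Gamma,\tilde d,t)$ for an admissible $\Gamma$.*

*Proof.* Rescale so that $i_j=0$. As in §3, a subsequence converges to a flat manifold $M_\infty$ with a positive $1$-Lipschitz function $\rho$, and $\rho^{-2}g_\infty$ is complete. By (S2) and remoteness, each $y\in M_\infty$ is the start of a geodesic of length $\rho(y)$ along which $\rho$ decreases at unit rate to $0$. Let $w_0$ be its initial unit vector.

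By completeness, $\exp_y$ is defined on the open ball of radius $\rho(y)$, and it is a local isometry there. Consequently
$$\rho(\exp_yw)\le|w-\rho(y)w_0| ,$$
with equality at $w=0$. So, in flat coordinates $z$, the function $\rho^2-|z|^2$ has an affine upper support at every point. It is therefore concave. Since $|\nabla\rho|=1$ almost everywhere,
$$\mu:=-\operatorname{div}(\rho^{1-n}\nabla\rho)=\rho^{-n}\big(n-\tfrac12\Delta\rho^2\big)$$
is a nonnegative measure.

In the charts (S1), $g_j\to\delta$ uniformly, $d\rho_j\rightharpoonup d\rho$ weakly, and $|d\rho_j|\to1=|d\rho|$. Thus $d\rho_j\to d\rho$ strongly in $L^2_{\rm loc}$. Along a subsequence, $\psi_{\alpha_j}$ converges uniformly to some $\psi\ge0$, with weakly convergent gradients. It follows that
$$m(\alpha_j)=\int\rho_j^{1-n}\langle d\rho_j,d\psi_{\alpha_j}\rangle\,d\mathrm{vol}_{g_j}\longrightarrow\int\psi\,d\mu\ge0 .$$
This proves (a).

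Under the hypothesis of (b), apply the same argument to the sum of the $\psi_\beta$ over all cells in a large ball. It gives $\mu=0$. Then $\rho^2-|z|^2$ is concave and harmonic, hence affine. Since $|\nabla\rho|=1$, we have $\rho=|z-z_0|$ locally.

The developing map therefore sends the universal cover of $M_\infty$ to $\mathbb R^n\setminus\{0\}$, with $\rho=|z|$. It is a local isometry for the complete metrics $\tilde g$, so it is a covering. Since $n\ge3$, it is a diffeomorphism. The deck group preserves $|z|$, so it is a finite subgroup of $O(n)$ acting freely. By (S1), a ball of definite radius about a unit vector embeds in the quotient. This bounds the order of the group. ∎

### 4.4 Tubes

Let $0<\eta\le1/100$. A cell $\alpha=(i,x)$ is **$\eta$-conical** if, for some admissible $\Gamma$, there is a map
$$G:\{z\in Z_\Gamma:|t-i|\le200\}\to M$$
that changes $t$ and $\tilde d$ by at most $\eta$, and whose image comes within $\tilde d$-distance $\eta$ of every point of $\tilde B(x,100)$.

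For such a cell, the set $U_\alpha=\tilde B(x,100)\cap\{|t-i|\le2\}$ has diameter less than $6$. It therefore contains exactly one point of each of $Q_{i-1}$, $Q_i$ and $Q_{i+1}$. These points define the *predecessor* of $\alpha$, the cell $\alpha$ itself, and its *successor*. Moreover $\psi_\alpha=(1-|t-i|)_+1_{U_\alpha}$, so
$$m(\alpha)=|U_\alpha\cap\{i-1<t<i\}|-|U_\alpha\cap\{i<t<i+1\}| . \tag{3}$$
If $\alpha$ and $\beta$ are conical, then $\beta$ is the successor of $\alpha$ exactly when $\alpha$ is the predecessor of $\beta$. In that case $U_\alpha$ and $U_\beta$ agree in $\{i-1\le t\le i+2\}$.

A **tube** is a sequence of conical cells $\alpha_i$ of levels $a\le i\le b$, each the successor of the previous one. Put $\mathcal U=\bigcup_i(U_{\alpha_i}\cap\Sigma_i)$. Then $\mathcal U\cap\Sigma_i=U_{\alpha_i}\cap\Sigma_i$, so $\mathcal U$ is relatively open and closed in $\{a\le t\le b\}$. In particular,
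$$\text{every cell within distance }\min(i-a,b-i)-2\text{ of }\alpha_i\text{ belongs to the tube.} \tag{4}$$

The next lemma shows that errors do not accumulate along a tube, however long it is.

**Lemma 5.** *For every $\kappa>0$ there are $L'$ and $\varepsilon'>0$ such that the following holds when $\varepsilon\le\varepsilon'$. Every cell at distance more than $L'$ from $P$ has $m\ge-\kappa$, and every finite tube of such cells has $\sum_i m(\alpha_i)\ge-\kappa$.*

*Proof.* The first assertion follows from Lemma 4(a). Suppose the second fails along a sequence of tubes, with $\varepsilon_j\to0$ and distance from $P_j$ tending to infinity.

By (3), $m(\alpha_i)=w_{i-1}-w_i$, where the $w_i$ are uniformly bounded slab volumes. Thus $w_b>w_{a-1}+\kappa$. By Lemma 4(a), $w_i\le w_{i-1}+\kappa_j$ along the $j$th tube, with $\kappa_j\to0$. Pass to a subsequence and choose
$$\lim w_{a-1}<w_*<\lim w_b,\qquad w_*\notin\mathbb Q\cdot\operatorname{vol}(S^{n-1}).$$

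Let $i_*$ be the first level with $w_{i_*}\ge w_*$. Then $i_*-a\to\infty$, and
$$w_*-q\kappa_j\le w_{i_*-q}<w_*\qquad(1\le q\le i_*-a).$$
Choose $q_j\to\infty$ with $2q_j\le i_*-a$ and $q_j\kappa_j\to0$. By (4), $m\to0$ on all cells at bounded distance from $\alpha_{i_*-q_j}$. Lemma 4(b) now gives a limit cylinder whose unit slabs have volume $w_*$. That volume is $\operatorname{vol}(S^{n-1})/|\Gamma|$, contrary to the choice of $w_*$. ∎

### 4.5 The count

**Proposition 6.** *For every $\eta\in(0,1/100]$ there is $\varepsilon=\varepsilon(n,v,\eta)\le\eta$ for which all but at most $N(n,v,\Lambda,\eta)$ cells are $\eta$-conical.*

*Proof.* By Lemma 4(b) and a contradiction argument, there are $\nu>0$ and an integer $L$ with the following property for all small $\varepsilon$. Call a cell *active* if $m\ge\nu$. Then every cell at distance more than $L$ from $P$ and from all active cells is $\eta$-conical.

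Let $\kappa\in(0,1)$, to be chosen below. Take $L'\ge L$ and $\varepsilon$ as in Lemma 5. Let $\mathcal N(k)$ be the number of active cells of level at most $k$. Divide the cells of level at most $k$ into three classes.

1. Cells within distance $L'$ of $P$. There are at most $N_1=(1+\Lambda\varepsilon^{-n/2})e^{C_0L'}$ of these.
2. Other cells within distance $L$ of an active cell. There are at most $N_2=e^{C_0L}\mathcal N(k+L+2)$ of these.
3. The remaining cells, which are all conical.

Split class 3 into maximal tubes. The first cell of each such tube has its predecessor in class 1 or 2, so there are at most $C(N_1+N_2)$ tubes. By Lemma 5, the sums of $m$ over the three classes are at least
$$-CN_1,\qquad \nu(\mathcal N(k)-N_1)-\kappa N_2,\qquad -C\kappa(N_1+N_2),$$
respectively. By (2), their total is $-|\{k<t<k+1\}|\le0$. Hence
$$\nu\,\mathcal N(k)\le C'N_1+C\kappa e^{C_0L}\,\mathcal N(k+L+2), \tag{5}$$
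where $C$ and $C'$ do not depend on $\kappa$.

Choose $\kappa$ so that $q:=C\kappa e^{C_0L}/\nu\le\frac12e^{-C_0(L+2)}$. By (S2), every cell of level at most $k$ lies within distance $k+1-\min t$ of $P$. So $\mathcal N(k)\le C_Me^{C_0k}$, for a constant $C_M$ that may depend on $M$. Iterating (5) $j$ times gives
$$\mathcal N(k)\le\frac{2C'N_1}{\nu}+q^jC_Me^{C_0(k+j(L+2))}.$$
Letting $j\to\infty$ shows that there are at most $2C'N_1/\nu$ active cells. Every nonconical cell lies within distance $L$ of one of them or of $P$. ∎

## 5. Proof of Theorem A

Choose $\varepsilon$ as in Proposition 6. In this section $o(1)$ denotes a quantity that tends to $0$ with $\eta$, uniformly for fixed $n$ and $v$.

**Lemma 7.** *Consider a tube with levels from $a$ to $b\le\infty$, where $b-a\ge100$. There are an admissible $\Gamma$ and a smooth embedding*
$$f:\{z\in Z_\Gamma:a+2<t<b-2\}\to\mathcal U$$
*whose image contains $\mathcal U\cap\{a+3\le t\le b-3\}$. It satisfies $|t\circ f-t|=o(1)$, and $\|f^*g-\delta\|_X=o(1)$ on each dyadic annulus.*

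*Proof.* Let $G_i$ be the map associated with $\alpha_i$. Comparing $G_i$ with $G_{i+1}$ gives an $O(\eta)$-Gromov–Hausdorff approximation between the slabs $\{|t-i|\le10\}$ of the two model cylinders. It changes $t$ by $O(\eta)$.

There are finitely many models. By Arzelà–Ascoli, this approximation is therefore $o(1)$-close to an isometry preserving $t$. Such an isometry comes from an isometry of the cross-sections. Precompose the $G_i$ successively with these isometries. Then all the $G_i$ use the same $Z_\Gamma$, and $\tilde d(G_i,G_{i+1})=o(1)$ on $\{|t-i|\le10\}$.

Set $F=G_i$ on $\{i\le t<i+1\}$. The $g$-length of a path is the integral of $e^t$ against $\tilde g$-length. Approximating paths by chains with steps $\sqrt\eta$ shows that $F$ changes $g$-distances by $o(1)|z|$ on $B(z,c'|z|)$, for a small fixed $c'$.

Apply Proposition 3 with $s=c'|z|$, using (S1). This gives $f$ and the estimates. If $f(z)=f(z')$, then $t(z)-t(z')=o(1)$. Comparison with a single $G_i$ gives $\tilde d(z,z')=o(1)$, so $z=z'$. The statement about the image follows from the density of the images of the $G_i$ and the ball inclusion in Proposition 3. ∎

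Fix $\eta=\eta(n,v)$ small enough for the arguments below. The predecessor of the first cell of a maximal tube is not conical. So, by Proposition 6, there are boundedly many maximal tubes. In the rest of this section, "bounded" means bounded in terms of $n,v,\Lambda$.

**Volume.** Each level has boundedly many cells. Therefore $\operatorname{vol}_g\Sigma_i\le Ce^{ni}$, and $\operatorname{vol}_g\{\rho\le R\}\le CR^n$. If $r\le c\rho(x)/2$, then (S1) bounds $\operatorname{vol}B(x,r)$. Otherwise $B(x,r)\subset\{\rho\le Cr\}$. This proves the upper volume bound.

**Bodies.** Parametrize every maximal tube with $b-a\ge100$ by Lemma 7. Distinct tubes have disjoint images, since a common point would give a common cell. Define the *depth* of $f(z)$ to be $\min(t(z)-a,\,b-t(z))$.

Let $W(\sigma)$ be $M$ with all points of depth at least $\sigma$ removed, and let $W=W(40)$. We call the annuli of depth between $10$ and $40$ *collars*.

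The set $W$ is covered by boundedly many $\tilde d$-balls of radius $11$. Hence it is covered by its collars and by boundedly many small chart balls contained in $W$. So it has boundedly many components, and $\rho$ varies by a bounded factor on each.

Rescale each component by an integer power of $e$ so that $1\le\rho\le C$ on it. With their intrinsic distances, the components are now uniformly totally bounded. The collar parametrizations are uniformly Lipschitz, and their domains belong to a finite list.

**Finiteness.** It suffices to show that every sequence $M_j$ in our class contains two diffeomorphic members. Pass to a subsequence along which the following data are constant: the incidence pattern of components and tubes, the groups $\Gamma$, and the rescaled collar domains. By Gromov's compactness theorem and Arzelà–Ascoli, we may also assume that the components converge, together with their collar parametrizations.

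Fix a small constant $s>0$. For large $j,j'$ there is a componentwise Gromov–Hausdorff approximation $F:W_j\to W_{j'}$, with error at most $\eta s$, which matches the collar coordinates up to $\eta s$. Apply Proposition 3 with $E=W_j(30)$. We obtain a smooth map $f$ within $o(1)s$ of $F$.

In collar coordinates, $f$ is within $o(1)s$ of the identity. It therefore lifts to a $\Gamma$-equivariant map $h$ with $|h-\mathrm{id}|=o(1)s$. By (F1), $[h]=o(1)$ on balls of radius $s$. Using Lemma 2, modify $f$ so that it is unchanged up to depth $20$ and is the identity in collar coordinates from depth $25$ to depth $40$.

The resulting map $W_j\to W_{j'}$ is an embedding on balls of radius comparable to $s$, and it is within $o(1)s$ of $F$. So it is injective.

At each end of a removed tube, this map is a translation of $t$ in the cylinder $Z_\Gamma$. It therefore extends across the tube by a reparametrization of $t$. We obtain a proper injective local diffeomorphism $M_j\to M_{j'}$, which is a diffeomorphism. ∎

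## 6. Ends and punctures

Lemma 7 gives coordinates with a small error on each annulus. We now make these errors summable.

**Lemma 8.** *Let $\Gamma$ be admissible. Let $g$ be a smooth $\Gamma$-invariant metric on $\{|z|>R\}$, or on $\{0<|z|<R\}$, with $\mathrm{Rm}\in L^{n/2}$. Suppose $\|g-\delta\|_X\le\eta$ on every dyadic annulus, where $\eta$ is small in terms of $n$ and $m_0$. Then (1) holds after a diffeomorphism between neighbourhoods of infinity, respectively of the vertex, in $Z_\Gamma$.*

*Proof.* Let $A_k'=\bigcup_{|i-k|\le2}A_i$. Let $\varepsilon_k$ be the $L^{n/2}$ norm of $\mathrm{Rm}$ on $\bigcup_{|i-k|\le3}A_i$. Then $\sum\varepsilon_k^{n/2}<\infty$, and after shrinking the domain we may assume $\varepsilon_k\le\eta$.

*Step 1: one annulus.* Rescale $A_k'$ to $A_0'$, and write $\approx$ for equality up to $O(\varepsilon_k)$. Call a map into $\mathbb R^n$ *almost flat* if it changes $g$-distances by $O(\varepsilon_k)$ on balls of a fixed small radius.

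By Lemma 1, almost flat maps exist on small balls. By (F3) and chaining, two almost flat maps on a ball or an annulus differ by one rigid motion, up to $O(\varepsilon_k)$.

Fix a fine triangulation of $A_0'$ and take an almost flat map $y_a$ near each vertex. Each edge gives a rigid motion $T_{ab}$ with $y_a\approx T_{ab}y_b$. Each triangle gives $T_{ab}T_{bc}\approx T_{ac}$. Normalize the $y_a$ so that $T_{ab}=\mathrm{id}$ along a spanning tree.

The fixed complex $A_0'$ is simply connected. So the loop determined by any edge contracts across boundedly many triangles, and $T_{ab}\approx\mathrm{id}$ for every edge. Using the nearest vertex at each point, we obtain an almost flat map $Y$ on $A_0'$.

The identity changes local $g$-distances by $O(\eta)$. After a rigid motion we may therefore assume $|Y-\mathrm{id}|\le C\eta$.

*Step 2: equivariance.* For $\gamma\in\Gamma$ we have $Y\gamma\approx T_\gamma Y$, with a rigid motion $T_\gamma=\gamma+O(\eta)$. Thus the equivariant map
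$$\bar Y=\frac1{|\Gamma|}\sum_\gamma\gamma^{-1}Y\gamma$$
satisfies $\bar Y\approx BY$ for an affine map $B=\mathrm{id}+O(\eta)$.

Equivariance gives $BT_\gamma\approx\gamma B$. Hence the linear part $B_0$ of $B$ satisfies $B_0B_0^T\approx\gamma B_0B_0^T\gamma^{-1}$. Let $Q$ be the average of the right side over $\Gamma$. Then $Q$ commutes with $\Gamma$, and $Q^{-1/2}B_0$ is orthogonal up to $O(\varepsilon_k)$.

So $Q^{-1/2}\bar Y$ is equivariant, almost flat, and within $C\eta$ of the identity. Scale back and call this map $Y_k$.

*Step 3: matching.* On $A_k'\cap A_{k+1}'$ we have
$$|Y_k-T_kY_{k+1}|\le C(\varepsilon_k+\varepsilon_{k+1})2^k$$
for a rigid motion $T_k$ with $|T_k(0)|\le C\eta2^k$. This motion commutes with $\Gamma$ up to the same error. Average its conjugates by $\Gamma$, and replace the linear part of the average by its orthogonal polar factor. We may thus assume that $T_k$ commutes with $\Gamma$ exactly.

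Choose rigid motions $S_k$ commuting with $\Gamma$ such that $S_{k+1}=S_kT_k$. At infinity, let the first $S_k$ be the identity. At the vertex, $S_k(0)$ converges to a $\Gamma$-fixed vector as $k\to-\infty$, and we translate so that the limit is $0$. In both cases $|S_k(0)|\le C\eta2^k$.

Put $F=S_kY_k$ on $\{2^k\le|z|<2^{k+1}\}$. This map is equivariant. Near $A_k$ it has two properties:

- it changes local distances by at most $C(\varepsilon_{k-1}+\varepsilon_k+\varepsilon_{k+1})2^k$;
- it is within $C\eta2^k$ of an orthogonal map commuting with $\Gamma$.

Apply Proposition 3 on the quotients, with $s=c'|z|$ and the charts of Lemma 1. By the second property, the resulting map $f$ is injective and $|f(z)|$ is comparable to $|z|$. Its image is open and closed near the end, so it contains a neighbourhood of the end. By the first property,
$$\|f_*g-\delta\|_{X(A_k)}\le C\sum_{|i-k|\le C}\varepsilon_i .$$
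This gives (1). ∎

**Proof of Theorem B.** Assume condition 1. By §5, $M$ is the union of a compact set and finitely many disjoint infinite tubes. Lemmas 7 and 8 give condition 2.

Conversely, assume condition 2. Then $\|\mathrm{Rm}\|_{L^{n/2}(A_k)}\le C\|g-\delta\|_{X(A_k)}$ for large $k$. Also $g$ is uniformly equivalent to a metric with exactly conical ends, and such a metric is noncollapsed. This gives condition 1.

To compactify, multiply $g$ by a smooth positive function equal to $|z|^{-4}$ far out on each end. In the coordinate $w=z/|z|^2$, the new metric is $\delta+\hat h$, where
$$\hat h(w)=O(w)\,(g-\delta)(w/|w|^2)\,O(w),\qquad O(w)=I-2\,\frac{w\otimes w}{|w|^2}.$$
By scale invariance, $\|\hat h\|_{X(A_{-k-1})}\le C\|g-\delta\|_{X(A_k)}$. So (1) implies that $\hat h\to0$ at the origin, $\partial\hat h\in L^n$, and $\partial^2\hat h\in L^{n/2}$. A point is removable for these Sobolev spaces. Thus $\delta+\hat h$ is a $\Gamma$-invariant $C^0\cap W^{2,n/2}$ metric on a ball. ∎

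**Proof of Theorem D.** Use $\rho=d(0,\cdot)$ in §4. Small closed balls about $0$ are compact, so (S2) holds near $0$. Theorem C gives (S1), with $\varepsilon\to0$ as $\rho\to0$. Cells whose levels tend to $-\infty$ therefore behave as remote cells, and Lemmas 4 and 5 hold for them with the same proofs. The upper volume bound shows that each level has boundedly many cells.

Repeat the count of Proposition 6 on the levels $k_0\le i\le k_1$, where $k_1$ is fixed and very negative. Class 1 now consists of the cells within $L+2$ levels of $k_0$ or $k_1$. By (2), the total sum of $m$ is bounded above independently of $k_0$. If $\mathcal N$ is the number of active cells in this range, we obtain
$$\nu\mathcal N\le C'+C\kappa e^{C_0L}\mathcal N ,$$
with $C'$ independent of $k_0$. Taking $\kappa$ small bounds $\mathcal N$.

So all cells of sufficiently low level are conical. Lemma 7, whose proof also works for $a=-\infty$, identifies a punctured neighbourhood of $0$ with a finite disjoint union of punctured cones. Punctured Euclidean balls are connected and simply connected, so there is one cone and its group is trivial. Lemma 8 gives (1) near the origin, and $g$ extends as in the preceding proof. ∎

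## 7. Proof of Corollary E

**1.** Theorem C gives $C\varepsilon$-charts of every radius at a fixed point. By (F1), they subconverge to a $(1+C\varepsilon)$-bi-Lipschitz homeomorphism $F:\mathbb R^n\to M$. Proposition 3, with $E=\mathbb R^n$ and $s=1$, turns $F$ into the required diffeomorphism.

**2.** The Gauss equation gives $|\mathrm{Rm}|\le C|\mathrm{II}|^2$, so we only need noncollapsing. The Michael–Simon inequality [MS] states that
$$\|u\|_{L^{n/(n-1)}}\le C(n)\int(|\nabla u|+|H||u|)$$
for compactly supported $u$. On an intrinsic ball where $\|H\|_{L^n}$ is small, the last term can be absorbed. The volumes $V(r)$ of concentric balls then satisfy $V^{(n-1)/n}\le CV'$, so $V(r)\ge c(n)r^n$.

Any ball $B(x,r)$ with $r<\operatorname{diam}M$ contains $N$ disjoint balls of radius $r/(4N)$, centred along a minimizing geodesic. For $N=N(n,\Lambda)$ large, $\|H\|_{L^n}$ is small on one of them. Hence $M$ is $v(n,\Lambda)$-noncollapsed, and Theorems A and B apply.

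Let $\Phi$ be the immersion in the lifted coordinates of an end, and put $\Phi_k(z)=2^{-k}\Phi(2^kz)$ on $A_0$. The Gauss formula and (1) give $\|D^2\Phi_k\|_{L^n}\to0$. So the mean $L_k$ of $D\Phi_k$ is close to a linear isometry, and in particular injective. Invariance gives $L_k\gamma=L_k$ for all $\gamma\in\Gamma$. Thus $\Gamma$ is trivial.

**3.** We work near $0$. By the Poincaré inequality, there are an affine function $\ell$ and a cutoff $\chi$ such that $w=\ell+\chi(u-\ell)$ equals $u$ near $0$ and $\sigma=\|D^2w\|_{L^n(\mathbb R^n)}$ is as small as we wish.

Let $w_j$ be mollifications of $w$. Their graphs are complete and satisfy $|\mathrm{II}|\le|D^2w_j|/\sqrt{1+|Dw_j|^2}$. Hence $\int|\mathrm{II}|^n\,d\mathrm{vol}\le\sigma^n$.

By the noncollapsing proved in part 2 and Theorem C, these graphs have $C\sigma^2$-charts $\varphi_j$ of radius $1$ at the points above $0$. As maps into $\mathbb R^{n+1}$, the charts satisfy $\|D^2\varphi_j\|_{L^n}\le C\sigma$, by the Gauss formula. By (F2), they are $(1+C\sigma)$-bi-Lipschitz. A subsequential uniform limit embeds $B_1$ in the graph of $w$ with the same constant. Its image is open in the graph by invariance of domain.

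**4.** Take a Yamabe minimizer of volume one [LP]. Its scalar curvature is a constant between $Y_0$ and $Y(S^4)$, and
$$Y_0\|u\|_{L^4}^2\le6\|\nabla u\|_{L^2}^2+Y(S^4)\|u\|_{L^2}^2 .$$
This gives $\operatorname{vol}B(x,r)\ge c(Y_0)r^4$ for $r\le1$ [Heb, Ch. 2]. Since the volume is one, the diameter is bounded, and so the metric is uniformly noncollapsed. The Chern–Gauss–Bonnet formula
$$8\pi^2\chi(M)=\int\Big(\tfrac14|W|^2-\tfrac12|\mathrm{Ric}_0|^2+\tfrac1{24}\mathrm{Scal}^2\Big)$$
bounds the $L^2$ norm of the trace-free Ricci tensor $\mathrm{Ric}_0$, and hence that of $\mathrm{Rm}$. Theorem A applies. ∎
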